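# A Glauberman–Isaacs correspondence for Brauer characters, and Navarro's coprime action conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Navarro conjectured in 1994 that if $A$ acts coprimely on a finite group $G$, then $A$ fixes exactly $|\mathrm{IBr}(C_G(A))|$ irreducible $p$-Brauer characters of $G$. Feng and Wu recently proved this for $p>3$. We prove it for all primes. More strongly, we obtain for every finite group a bijection that is equivariant under automorphisms and preserves Clifford obstruction classes. We also complete the verification of the inductive Brauer–Glauberman condition for all simple groups and all primes.

## 1. Introduction

Fix a prime $p$ and let $k=\overline{\mathbb F}_p$. Write $\mathrm{IBr}_A(G)$ for the set of $A$-invariant irreducible $p$-Brauer characters of $G$. If $(|A|,|G|)=1$, the Glauberman–Isaacs correspondence is a bijection $\mathrm{Irr}_A(G)\to\mathrm{Irr}(C_G(A))$. Navarro [Na94] proposed the modular analogue
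$$|\mathrm{IBr}_A(G)|=|\mathrm{IBr}(C_G(A))|.$$

### Previous results

- Uno [Un] proved the equality for $p$-solvable $G$. For cyclic $A$ it follows from Brauer's permutation lemma.
- Späth and Vallejo [SV] reduced it to the two-part *inductive Brauer–Glauberman (iBG) condition* on simple groups.
- Farrell and Ruhstorfer [FR] proved the second part of that condition for all simple groups.
- Navarro, Späth and Tiep [NST] verified the condition for groups not of Lie type, in defining characteristic, and for cyclic outer automorphism groups. Feng and Späth [FS] verified it in type $A$.
- Feng and Wu [FW] verified it at good primes, and so proved the conjecture for $p>3$. This is the best previous result known to us.

### New results

For $N\trianglelefteq R$ and $\theta\in\mathrm{IBr}(N)$, let $[\theta]\in H^2(R_\theta/N,k^\times)$ be the class of the factor set of an associated projective representation. It is the obstruction to extending $\theta$ to its stabilizer $R_\theta$.

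**Theorem A.** *Let $T$ be a finite group, $G\trianglelefteq T$ and $A\le T$, with $(|A|,|G|)=1$ and $GA\trianglelefteq T$. Put $H=N_T(A)$ and $C=C_G(A)$, so that $T=GH$ and $G\cap H=C$. For every prime $p$ there is an $H$-equivariant bijection*
$$\Omega:\mathrm{IBr}_A(G)\to\mathrm{IBr}(C)$$
*such that, for every $\varphi$:*

1. *$\varphi$ and $\Omega(\varphi)$ lie over the same Brauer character of $Z(T)\cap G$;*
2. *$[\varphi]=[\Omega(\varphi)]$ under the isomorphism $T_\varphi/G\cong H_\varphi/C$.*

Taking $T=G\rtimes A$ gives the following.

**Corollary B.** *Navarro's conjecture holds for all finite groups and all primes.*

Applied to all subgroups of $A$, this shows that $\mathrm{IBr}(G)$ and the set of $p$-regular classes of $G$ are isomorphic $A$-sets.

**Theorem C.** *Every non-abelian finite simple group satisfies the iBG condition at every prime.*

Corollary B is new for $p=2,3$, and Theorem C is new at the remaining bad primes. Theorem A goes beyond the numerical statement at every prime. We do not claim that $\Omega$ is canonical. The proofs use the classification of finite simple groups, but no result of [FW].

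### Method

We use the main idea of Späth's paper [Sp1], completed in [Sp2]: diagonal and graph–field automorphisms act *transversally* on characters. Each diagonal orbit has a member whose stabilizer splits and which extends to its graph–field stabilizer. We also adapt her observation [Sp1, Prop. 5.3] that certain cuspidal characters with small diagonal stabilizer must be graph-invariant.

Feng and Wu combine transversality with the basic sets of Geck and Hiss, which require a good prime. We replace basic sets by an invertible matrix that links $\mathrm{IBr}_A(G)$ directly to $\mathrm{IBr}(C)$ when $A$ is cyclic (Lemma 2.3).

Conlon's argument [Co], also used in [FW], then handles hypoelementary groups of outer automorphisms (§3). Outside type $A$, other groups occur only for $E_6$ and $D_4$. There, transversality and forced graph-invariance reduce the problem to the hypoelementary case (§4).

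Section 5 proves Theorem A. Section 6 gives a second, shorter proof of Corollary B that needs no Lie theory beyond the structure of automorphism groups.

## 2. Preliminaries

We use standard facts on coprime action freely. Let $K\le G$ be normal subgroups of $T$. We also use the following Clifford theory (see [Na, Ch. 8] and [Is, Ch. 13]).

**(C1)** For $\theta\in\mathrm{IBr}(K)$, induction is a $T_\theta$-equivariant bijection $\mathrm{IBr}(G_\theta|\theta)\to\mathrm{IBr}(G|\theta)$. If $\eta\mapsto\varphi$, then $T_\varphi=GT_{\theta,\eta}$ and $[\varphi]=[\eta]$, as one sees by inducing an associated projective representation.

**(C2)** Suppose $\theta$ is $T$-invariant. Then the $T/G$-set $\mathrm{IBr}(G|\theta)$, together with the obstruction classes of its members, depends only on $G/K\trianglelefteq T/K$ and $[\theta]$. Indeed, the relevant projective representations are $\mathcal P\otimes\mathcal Q$, with $\mathcal P$ associated to $\theta$ and $\mathcal Q$ defined modulo $K$.

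**(C3)** If $A$ acts coprimely on $G$ and stabilizes $K$, each member of $\mathrm{IBr}_A(G)$ lies over exactly one $C_G(A)$-orbit in $\mathrm{IBr}_A(K)$.

For ordinary characters, the Glauberman–Isaacs correspondence has all the properties in Theorem A. Equality of the obstruction classes is due to Dade [Da] and Turull [Tu] for $A$ of prime power order, and follows for solvable $A$ by iteration. For $|G|$ odd it is due to Isaacs [Is73]; see also Ladisch [La]. Applying this to $T/O_p(G)$ gives:

**(GI)** Theorem A holds if $G$ has a normal Sylow $p$-subgroup.

The argument for part (b) of the next lemma goes back to Dade, Gagola and Schmid; see [FW, §3].

**Lemma 2.1.** *Let $N\trianglelefteq R$, let $\varphi\in\mathrm{IBr}(N)$ be $R$-invariant, and let $r$ be a prime.*

*(a) The permutation module $\mathbb F_r\mathrm{IBr}(N)$ of $\mathrm{Out}(N)$ is a direct summand of $\mathbb F_r\mathrm{Irr}(N)$.*

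*(b) If $R/N$ is an $r$-group and every $R$-invariant $\chi\in\mathrm{Irr}(N)$ extends to $R$, then $\varphi$ extends to $R$.*

*(c) Every prime dividing the order of $[\varphi]$ divides $|N|$.*

*Proof.* For $\psi\in\mathrm{IBr}(N)$, the function $\psi^*(g)=\psi(g_{p'})$ is a generalized character [Na, 2.15]. So $\psi\mapsto\psi^*$ is an equivariant section of the decomposition map. This proves (a).

For (b), write $\varphi^*=\sum a_\chi\chi$. Then $\sum a_\chi d_{\chi\varphi}=1$, and the summands are constant on $R$-orbits. Hence $r\nmid d_{\chi\varphi}$ for some invariant $\chi$. Reduce an extension of $\chi$ modulo $p$. Some constituent restricts to $e\varphi$ with $r\nmid e$. Thus $[\varphi]^e=1$, and so $[\varphi]=1$.

For (c), let $r\nmid|N|$ and apply (b) to a Sylow $r$-subgroup of $R/N$. The hypothesis of (b) holds by [Is, 8.16]. ∎

**Lemma 2.2.** *Let $U$ act on the characters of $N$ through $\mathrm{Out}(N)$. Suppose that either $U$ is a $2$-group and $n=|U|$, or $U\cong S_3$ and $n\in\{2,6\}$. If $U$ has no orbit of length $n$ on $\mathrm{Irr}(N)$, then it has none on $\mathrm{IBr}(N)$.*

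*Proof.* Use Lemma 2.1(a) and the Krull–Schmidt theorem. In the first case, the regular module $\mathbb F_2U$ is indecomposable.

In the second case, the transitive permutation modules over $\mathbb F_3$ of degrees $1,2,3,6$ are
$$\mathbf 1,\qquad \mathbf 1\oplus\mathrm{sgn},\qquad P(\mathbf 1),\qquad P(\mathbf 1)\oplus P(\mathrm{sgn}),$$
where $P(\cdot)$ denotes a projective cover. The summand $\mathrm{sgn}$ occurs only in degree $2$, and $P(\mathrm{sgn})$ only in degree $6$. ∎

**Lemma 2.3.** *Let $B=\langle b\rangle$ act coprimely on $G$, with $p\nmid|B|$. Put $C=C_G(B)$ and $\mathcal O=\mathbb Z[e^{2\pi i/|B|}]$. For each $\theta\in\mathrm{IBr}_B(G)$ choose an extension $\hat\theta$ to $G\rtimes B$, and write*
$$\hat\theta(cb)=\sum_{\psi\in\mathrm{IBr}(C)}m_{\theta\psi}\,\psi(c)\qquad(c\in C\ \ p\text{-regular}).$$
*Then $M=(m_{\theta\psi})$ is a square matrix, invertible over $\mathcal O$. Moreover, $|\mathrm{IBr}_B(G|\nu)|=|\mathrm{IBr}(C|\nu)|$ for all $Z\le C\cap Z(G)$ and $\nu\in\mathrm{IBr}(Z)$.*

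*Proof.* Let $V$ afford $\hat\theta$. The eigenspaces $V_\lambda$ of $b$ are $kC$-modules. Lifting the eigenvalues $\lambda$ to $\mathcal O$, we have
$$m_{\theta\psi}=\sum_\lambda\lambda\,[V_\lambda:\psi]\in\mathcal O.\tag{1}$$
The matrix is square by Brauer's permutation lemma and [Is, 13.10].

Let $\beta\in\mathrm{Irr}(C)$. By Glauberman's theorem [Is, 13.6], there are $\hat\chi\in\mathrm{Irr}(G\rtimes B)$ and a sign $\varepsilon$ such that $\beta(c)=\varepsilon\hat\chi(cb)$ for all $c\in C$.

Decompose $\hat\chi$ modulo $p$. A constituent lying over a non-invariant character of $G$ is induced from a proper normal subgroup containing $G$, so it vanishes on $Gb$. Every other constituent is some $\hat\theta$ times a linear character of $B$.

Hence the reduction of $\beta$ lies in the $\mathcal O$-span of the rows of $M$. These reductions span $\mathbb Z\mathrm{IBr}(C)$, so $M$ is invertible. Finally, by (1), $M$ is block diagonal with respect to the characters $\nu$. ∎

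## 3. Quasisimple groups

### 3.1 Central equivalence

Let $C\le G$, and let $\mathrm{inn}(C)\le\mathrm{Aut}(G)$ be the group of conjugations by elements of $C$. Let $U\le\mathrm{Aut}(G)$ stabilize $C$ and contain $\mathrm{inn}(C)$. Put $\bar U=U/\mathrm{inn}(C)$.

Let $\varphi$ be a $U$-invariant irreducible Brauer character of $G$ or of $C$, afforded by a representation $\rho$ on $V$. Define
$$\widehat U(\varphi)=\{(u,f)\in U\times\mathrm{GL}(V): f\rho(x)f^{-1}=\rho(u(x))\text{ for all }x\}.$$
This is a central extension of $U$ by $k^\times$. It receives the homomorphism $\iota:c\mapsto(\mathrm{inn}\,c,\rho(c))$ from $C$.

Write $\varphi\sim_U\varphi'$ if there is an isomorphism $\widehat U(\varphi)\to\widehat U(\varphi')$ that induces the identity on $U$ and on $k^\times$ and commutes with $\iota$. This equivalence relation passes to subgroups and is compatible with conjugation. Equivalent characters lie over the same character of $C\cap Z(G)$.

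Suppose now that $\varphi$ and $\varphi'$ lie over the same character of $C\cap Z(G)$. Choose representatives $t_x\in U$ for $x\in\bar U$, and elements $c_{x,y}\in C$ with $t_xt_y=\mathrm{inn}(c_{x,y})t_{xy}$. Lifts of the $t_x$ to $\widehat U(\varphi)$ satisfy
$$\hat t_x\hat t_y=a(x,y)\,\iota(c_{x,y})\,\hat t_{xy},\qquad a(x,y)\in k^\times.$$
Define $\hat t'_x$ and $a'$ likewise for $\varphi'$.

By associativity, $a$ and $a'$ have the same coboundary. So $a/a'$ defines a class
$$\delta_U(\varphi,\varphi')\in H^2(\bar U,k^\times).$$
This class is compatible with restriction to subgroups. It vanishes exactly when the lifts can be chosen with $a=a'$, that is, when $\varphi\sim_U\varphi'$.

### 3.2 The iBG condition

Let $X$ be the universal covering group of a non-abelian simple group $S$. Let $B\le\mathrm{Aut}(X)$ have order prime to $|X|$. Put
$$C=C_X(B),\qquad\Gamma=C_{\mathrm{Aut}(X)}(B),\qquad Y=\mathrm{IBr}_B(X),\qquad Y'=\mathrm{IBr}(C).$$

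If $B\ne1$, then $S$ is of Lie type and $B$ is conjugate to a group of field automorphisms [GLS, 2.5.12, 7.1.2]. In all cases:

**(F)** $B$ is cyclic and embeds in the abelianization of $\mathrm{Out}(X)$. In particular, $N_{\mathrm{Aut}(X)}(B)=\Gamma$.

By coprime action, $\bar\Gamma=\Gamma/\mathrm{inn}(C)$ embeds in $\mathrm{Out}(X)$.

**Theorem 3.1.** *There is a $\Gamma$-equivariant bijection $\Omega_X:Y\to Y'$ with $\theta\sim_{\Gamma_\theta}\Omega_X(\theta)$ for all $\theta$.*

This is the first part of the iBG condition [SV, Def. 6.1]. That definition uses the $B$-invariant characters of $CZ(X)=C\times[Z(X),B]$, which are just the characters of $C$. It asks for associated projective representations with equal factor sets and equal scalars on the elements $c^{-1}\cdot\mathrm{inn}(c)$. This is the relation $\sim$.

The second part of the condition is [FR, Theorem A]. In our notation it gives:

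**(FR)** For each $m\ge1$ prime to $|X|$, there is an $\mathrm{Aut}(X)$-equivariant permutation $f_m$ of $\mathrm{IBr}(X)$ with the following property. For $U=\mathrm{Aut}(X)_\theta$, there is a homomorphism $\widehat U(\theta)\to\widehat U(f_m\theta)$ over $U$ that is $a\mapsto a^m$ on $k^\times$ and commutes with $\iota$ on all of $X$.

So Theorem C follows from Theorem 3.1, which we now prove. We may assume $B\neq1$. Until the end of §4 we also assume $p\nmid|B|$.

**Lemma 3.2.** *For $\theta\in Y$, the group $\Gamma_\theta$ fixes every extension of $\theta$ to $X\rtimes B$.*

*Proof.* Since $\Gamma$ centralizes $B$, an element that fixes one extension fixes all of them. Let $\gamma\in\Gamma_\theta$ have order a power of a prime $r$.

If $r\nmid|B|$, the number of extensions is prime to $r$, so $\gamma$ fixes one. If $r$ divides $|B|$, then $B\langle\gamma\rangle$ has order prime to $|X|$ and is cyclic by (F). So $\theta$ extends to $X\rtimes B\langle\gamma\rangle$. ∎

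We may therefore choose the extensions $\hat\theta$ equivariantly. The matrices $M$ and $M^{-1}$ of Lemma 2.3 are then $\Gamma$-invariant.

Call a subgroup $U$ with $\mathrm{inn}(C)\le U\le\Gamma$ *balanced* if every $\sim_U$-class of $U$-invariant characters has equally many members in $Y$ and in $Y'$.

**Lemma 3.3.** *If every such $U$ is balanced, then Theorem 3.1 holds.*

*Proof.* Take a character in $Y\sqcup Y'$ whose stabilizer $U$ has maximal order. The other set contains a $\sim_U$-equivalent character, and by maximality its stabilizer is also $U$. Match the two orbits. Removing them preserves all the counting equalities, so we can repeat. ∎

### 3.3 Hypoelementary groups

A group is *hypoelementary* if, for some prime $r$, it has a normal Sylow $r$-subgroup with cyclic quotient. This property passes to subgroups.

**Proposition 3.4.** *If $\bar U$ is hypoelementary, then $U$ is balanced.*

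*Proof.* Write $\bar U=\bar P\rtimes\langle u\rangle$, with $\bar P$ an $r$-group and $u$ an $r'$-element. Let $P$ be the preimage of $\bar P$ in $U$. Let $\mathfrak r$ be a maximal ideal of $\mathcal O$ containing $r$.

Let $M^P$ be the submatrix of $M$ on the $P$-fixed rows and columns. Consider the entries of $MM^{-1}$ and $M^{-1}M$ with $P$-fixed indices. Each nontrivial $P$-orbit of summation indices contributes a multiple of $r$. Hence $M^P$ is invertible modulo $\mathfrak r$.

*Claim: if $\theta,\psi$ are $P$-fixed and $m_{\theta\psi}\notin\mathfrak r$, then $\theta\sim_P\psi$.*

By (1), some multiplicity $[V_\lambda:\psi]$ is prime to $r$. In particular, $\theta$ and $\psi$ lie over the same character of $C\cap Z(X)$.

By Lemma 3.2, the action of $\widehat P(\theta)$ on $V$ commutes with $b$, so it preserves $V_\lambda$. By Clifford's theorem, each composition factor of this module either is $\psi$-isotypic on $C$ or does not involve $\psi$. So some factor $V_1$ restricts to $V_\psi^{\oplus e}$ with $r\nmid e$, where $V_\psi$ affords $\psi$.

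The maps $f\mapsto\hat t_x f(\hat t'_x)^{-1}$ on $\mathrm{Hom}_C(V_\psi,V_1)$ form a projective representation of $\bar P$. It has degree $e$ and factor set $a/a'$. Taking determinants gives $\delta_P(\theta,\psi)^e=1$. This class has $r$-power order, so it is trivial. The claim follows.

Thus, modulo $\mathfrak r$, the matrix $M^P$ is block diagonal with respect to the $\sim_P$-classes. For a $u$-stable class, the corresponding block is an isomorphism between two permutation modules of $\langle u\rangle$ in characteristic $r$. Comparing their Brauer characters at $u$, the class has equally many $U$-fixed members in $Y$ and in $Y'$. A class that is not $u$-stable has no $U$-fixed members.

Finally, the other Sylow subgroups of $\bar U$ are cyclic. So restriction $H^2(\bar U,k^\times)\to H^2(\bar P,k^\times)$ is injective, and $\sim_U$ agrees with $\sim_P$ on $U$-fixed characters. ∎

By [GLS, 2.5.12], the group $\mathrm{Out}(S)$ is as follows.

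- It is cyclic for $G_2$, $F_4$, $E_8$, ${}^3D_4$ and the Suzuki and Ree groups.
- It is hypoelementary with $r=2$ for $B_n$, $C_n$, $D_n$ ($n\ge5$), ${}^2D_n$, $E_7$, and $E_6(q)$ with $q\not\equiv1\pmod 3$.
- It is hypoelementary with $r=3$ for ${}^2E_6$.

Theorem 3.1 follows in these cases. For linear and unitary groups it holds at all primes by Feng and Späth [FS]. It remains to treat $D_4(q)$, and $E_6(q)$ with $q\equiv1\pmod3$.

## 4. Transversality in types $E_6$ and $D_4$

Let $S=\mathbf G^F/Z(\mathbf G^F)$ be one of these groups, with $\mathbf G$ simply connected. Let $D$ be the group of outer diagonal automorphisms, $E$ the group of graph–field automorphisms, and $\Lambda\le E$ the group of graph automorphisms. Write $SD$ for the inner-diagonal group, so that $\mathrm{Aut}(S)=SD\rtimes E$.

There is a cyclic group $\Phi$ such that
$$E=\Lambda\times\Phi,\qquad\mathrm{Out}(S)=\Sigma\times\Phi,\qquad\text{where }\Sigma=D\rtimes\Lambda.$$
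For $D_4$ take the field automorphisms, and for $E_6$ take $\Phi=C_E(D)$. Fix $\tau\in\Lambda$ as in the table.

| $S$ | $D$ | $\Lambda$ | $\Sigma$ | order of $\tau$ |
|---|---|---|---|---|
| $E_6(q)$, $q\equiv1 \pmod 3$ | $C_3$ | $C_2$ | $S_3$ | 2 |
| $D_4(q)$, $q$ odd | $C_2^2$ | $S_3$ | $S_4$ | 3 |
| $D_4(q)$, $q$ even | $1$ | $S_3$ | $S_3$ | 3 |

Then $\langle\tau\rangle\trianglelefteq E$. The element $\tau$ acts coprimely and without nontrivial fixed points on $D$, on $Z(\mathbf G^F)$ and on their character groups. The only $\tau$-stable subgroups of $D$ are $1$ and $D$. In particular:

**(U)** Every $\tau$-stable $D$-orbit of characters has exactly one $\tau$-fixed member.

We use four known results.

**(S1) Transversality** [Sp2, Theorem A]. There is an $E$-stable set of representatives for the $D$-orbits on $\mathrm{Irr}(\mathbf G^F)$, and each representative $\chi$ extends to $\mathbf G^F\rtimes E_\chi$. For $D_4(2)$ this is trivial, since $D=1$ and $E=S_3$ has cyclic Sylow subgroups.

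**(S2)** Every $D$-invariant $\chi\in\mathrm{Irr}(S)$ extends to $SD$. This follows from Lusztig's multiplicity-freeness theorem [Lu]: extend $\chi$ to a regular embedding, then twist by a linear character to make the centre act trivially.

**(S3) Equivariant Jordan decomposition** ([Lu], [CS, Theorem 3.1], [Sp2, Theorem B]). The $D$-orbits on $\mathrm{Irr}(\mathbf G^F)$ correspond to the $\mathbf G^{*F}$-classes of pairs $(s,\lambda)$. Here $s\in\mathbf G^{*F}$ is semisimple and $\lambda$ is a unipotent character of $C^\circ_{\mathbf G^*}(s)^F$. Moreover:

- graph automorphisms act through the dual graph automorphisms;
- the orbit has length $|C_{\mathbf G^*}(s)^F_\lambda:C^\circ_{\mathbf G^*}(s)^F|$;
- its members are trivial on the centre exactly when $s$ lifts to $\mathbf H^F$, where $\mathbf H$ is the simply connected cover of $\mathbf G^*$.

**(S4)** [GM, §4.5]. Unipotent characters depend only on the adjoint quotient and are fixed by diagonal automorphisms. In type $A$ they are labelled by partitions, and isomorphisms preserve the labels. In split type $D_4$, the graph group $S_3$ has only orbits of lengths $1$ and $3$ on them.

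**Lemma 4.1.** *The following hold for both $\mathrm{Irr}(S)$ and $\mathrm{IBr}(S)$.*

*(a) If $D\ne1$, every regular $D$-orbit is $\Lambda$-stable.*

*(b) Every $\tau$-fixed character is $\Lambda$-fixed.*

*Proof.* Part (b) has content only in type $D_4$. We first treat ordinary characters.

Let $\mathcal J$ be the set of $\mathbf H^F$-classes of pairs $(t,\lambda)$, with $t\in\mathbf H^F$ semisimple and $\lambda$ a unipotent character of $C_{\mathbf H}(t)^F$. The centralizer $C_{\mathbf H}(t)$ is connected, and $F$ acts trivially on $Z(\mathbf H)$.

The group $\Sigma^*=Z(\mathbf H)\rtimes\Lambda$ acts on $\mathcal J$, with the centre multiplying $t$. By (S3), the $D$-orbits on $\mathrm{Irr}(S)$ correspond to the $Z(\mathbf H)$-orbits on $\mathcal J$. Regular $D$-orbits correspond to $Z(\mathbf H)$-fixed points.

Put $(Q,Q^+)=(Z(\mathbf H),\Sigma^*)$ in case (a), and $(Q,Q^+)=(\langle\tau\rangle,\Lambda)$ in case (b).

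*Claim: every $Q$-fixed class $(t,\lambda)\in\mathcal J$ is $Q^+$-fixed.*

We use the alcove description of semisimple classes (see [Bo]). The $\mathbf H$-class of $t$ corresponds to a point of the closed fundamental alcove. The group $\Sigma^*$ permutes the barycentric coordinates through the symmetries of the extended Dynkin diagram. The Dynkin diagram $\Delta_t$ of $C_{\mathbf H}(t)$ is the proper subdiagram on which the coordinates vanish.

In each case, $Q$ and $Q^+$ have the same orbits on the nodes. So $Q^+$ fixes the point, and hence the $\mathbf H^F$-class of $t$. It therefore acts on the unipotent characters of $C_{\mathbf H}(t)^F$. It does so through automorphisms that commute with $F$ and induce the natural action on $\Delta_t$.

The nonempty proper $Q^+$-stable subdiagrams have the following types.

- $E_6$, case (a): $A_1$, $A_1^3$, $A_1^3\times A_1$, $A_2^3$, $D_4$.
- $D_4$, case (a): $A_1$, $A_1^4$.
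- $D_4$, case (b): $A_1$, $A_2$, $A_1^3$, $A_1^3\times A_1$, $D_4$.

Suppose $\Delta_t=D_4$. Then $Q^+$ induces $S_3$ and $Q$ induces triality. Since $F$ commutes with $S_3$, the form is split. The claim follows from (S4).

Otherwise $\Delta_t$ consists of at most one stable component and at most one family of three or four components, all of type $A$. On such a family, $Q$ is transitive and $Q^+$ induces the full symmetric group. Since $F$ commutes with $Q^+$, it stabilizes every component. So $\lambda$ is given by one partition for each component. Invariance under $Q$ makes these partitions equal along the family, and then $Q^+$ fixes $\lambda$. This proves the claim.

The claim gives (a) for $\mathrm{Irr}(S)$. For (b), let $\chi$ be $\tau$-fixed. The corresponding $Z(\mathbf H)$-orbit is $\tau$-stable of $2$-power length, so it contains a $\tau$-fixed point. By the claim, the $D$-orbit of $\chi$ is $\Lambda$-stable. By (U), $\Lambda$ fixes $\chi$.

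Lemma 2.2 now transfers both statements to $\mathrm{IBr}(S)$:

- for (b), use the group $\Lambda$ and $n=2$;
- for (a) in type $E_6$, use $\Sigma$ and $n=6$;
- for (a) in type $D_4$, use $D\langle\gamma\rangle$ and $n=8$, for each involution $\gamma\in\Lambda$. ∎

**Lemma 4.2.** *Every $\tau$-fixed $\varphi\in\mathrm{IBr}(S)$ extends to $\mathrm{Aut}(S)_\varphi$.*

*Proof.* By (U) and the normality of $\langle\tau\rangle$ in $E$, we have $\mathrm{Out}(S)_\varphi=D_\varphi E_\varphi$. Also by (U), a $\tau$-fixed ordinary character belongs to the transversal of (S1). Hence:

$(*)$ Every $\tau$-fixed $\chi\in\mathrm{Irr}(S)$ extends to $S\rtimes E_\chi$.

We first extend $\varphi$ to $S\rtimes E_\varphi$. It suffices to treat the noncyclic Sylow subgroups of $E_\varphi$. The Sylow subgroup containing $\tau$ is handled by $(*)$ and Lemma 2.1(b).

The only other case is a Sylow $2$-subgroup in type $D_4$. By Lemma 4.1(b), it has the form $\langle\gamma\rangle\times\langle e\rangle$, with $\gamma\in\Lambda$ and $e\in\Phi$. Put $N=S\rtimes\langle e\rangle$.

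Let $\chi'\in\mathrm{Irr}(N)$ be $\tau$-fixed. The number of constituents of $\chi'|_S$ is a power of $2$, so some constituent $\chi$ is $\tau$-fixed. By Lemma 4.1(b) and $(*)$, $\chi$ extends to $S\rtimes(\Lambda\times\langle e\rangle_\chi)$. So $\Lambda$ fixes one extension of $\chi$ to $S\langle e\rangle_\chi$, and therefore fixes all of them. Since $\chi'$ is induced from one of these, $\Lambda$ fixes $\chi'$.

By Lemma 2.2, every $\tau$-fixed member of $\mathrm{IBr}(N)$ is $\Lambda$-fixed. The number of extensions of $\varphi$ to $N$ is a power of $2$, so one of them is $\tau$-fixed. It is then $\gamma$-fixed and extends to $N\langle\gamma\rangle$. Thus $\varphi$ extends to $S\rtimes E_\varphi$.

If $D_\varphi=1$, we are done. Otherwise $D_\varphi=D$, and $\varphi$ extends to $SD$ by (S2) and Lemma 2.1(b). These extensions form a torsor under $\mathrm{Hom}(D,k^\times)$. Exactly one of them is $\tau$-fixed, so that one is $E_\varphi$-invariant.

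Let $\rho_1$ afford it, and let $\rho_2$ be a representation of $S\rtimes E_\varphi$ agreeing with $\rho_1$ on $S$. By Schur's lemma, $xy\mapsto\rho_1(x)\rho_2(y)$, for $x\in SD$ and $y\in E_\varphi$, is a representation of $SD\rtimes E_\varphi$. ∎

**Proposition 4.3.** *For these groups $S$, every $U$ is balanced.*

*Proof.* We may take $B$ to be generated by a standard Frobenius map $F_0$. Then $q=q_0^{|B|}$, and $|B|$ is prime to $6$. Since $q>2$, we have $X=\mathbf G^F$.

Also $C=\mathbf G^{F_0}$, $Z(C)=Z(X)$ and $\Gamma=\mathbf G_{\rm ad}^{F_0}\rtimes E$. The group $S_0=C/Z(C)$ belongs to the same row of the table as $S$. Thus $\bar\Gamma=\Sigma\times\Phi$, and restriction to $C$ identifies $D$, $\Lambda$ and $\tau$ with their counterparts for $S_0$. Lemmas 4.1 and 4.2 therefore apply to both
$$Y_1=\mathrm{IBr}_B(S)\subseteq Y\qquad\text{and}\qquad Y_1'=\mathrm{IBr}(S_0)\subseteq Y'.$$

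If $\bar U\cap\Sigma$ has prime power order, then $\bar U$ is hypoelementary and Proposition 3.4 applies. Otherwise, after conjugation, $\tau\in\bar U$.

Every $U$-fixed character $\varphi$ then lies in $Y_1$ or $Y_1'$. By Lemma 4.2, $\widehat U(\varphi)\cong U\times k^\times$, with $\iota(c)=(\mathrm{inn}\,c,1)$. So all $U$-fixed characters are $\sim_U$-equivalent. It remains to show that $|Y^U|=|Y'^U|$.

By Lemma 4.1(b), we may replace $\bar U$ by $\langle\bar U,\Lambda\rangle$ without changing its fixed points. Its projection to $\Sigma$ is then $\Lambda$ or $\Sigma$. Since the normal closure of $\Lambda$ in $\Sigma$ is $\Sigma$, we get
$$\bar U=\Lambda\times\Phi'\qquad\text{or}\qquad\bar U=\Sigma\times\Phi'$$
for some $\Phi'\le\Phi$.

In the first case, the fixed points are those of the hypoelementary group $\langle\tau\rangle\times\Phi'$, and we are done.

In the second case we may assume $D\ne1$. A $\tau$-fixed character is either $D$-fixed or lies in a regular $D$-orbit. By Lemma 4.1(a) and (U), each regular $D$-orbit in $Y_1$ has exactly one $\tau$-fixed member. That member is $\Phi'$-fixed exactly when the orbit is $\Phi'$-stable. Hence
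$$|Y^U|=|Y^{\langle\tau\rangle\times\Phi'}|-\#\{\Phi'\text{-stable regular }D\text{-orbits in }Y_1\},$$
and the same formula holds for $Y'$.

The first terms agree by Proposition 3.4. That proposition also applies to every subgroup of $D\times\Phi'$. Since $\sim$ preserves central characters, each such subgroup has equally many fixed points on $Y_1$ and $Y_1'$. So these are isomorphic $(D\times\Phi')$-sets, and the second terms agree. ∎

This proves Theorem 3.1 when $p\nmid|B|$.

If $p$ divides $|B|$, then $X$ is a $p'$-group and we work over $\mathbb C$. For the canonical extensions, $M$ is the signed permutation matrix of the Glauberman correspondence [Is, 13.6]. The proof of the claim in Proposition 3.4 applies over $\mathbb C$. For corresponding characters, it shows that $\delta$ vanishes on every Sylow subgroup of their stabilizer in $\bar\Gamma$, and hence vanishes. Reducing modulo $p$ completes the proof of **Theorem 3.1 and Theorem C**. ∎

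## 5. Proof of Theorem A

### 5.1 Direct powers

**Proposition 5.1.** *Let a finite group $H$ act on a direct power $N$ of the universal covering group $X$, permuting the factors transitively. Let $A\trianglelefteq H$ have order prime to $p|X|$. Then there are:*

- *a group $W\le\mathrm{Aut}(N)$ that stabilizes $C_N(A)$ and contains both $\mathrm{inn}(C_N(A))$ and the image of $H$;*
- *a $W$-equivariant bijection $\Omega_N:\mathrm{IBr}_A(N)\to\mathrm{IBr}(C_N(A))$ with $\theta\sim_{W_\theta}\Omega_N(\theta)$ for all $\theta$.*

*Proof. Coordinates.* Fix a factor $X$, with index $0$. Let $B\le\mathrm{Aut}(X)$ be induced by its stabilizer $A_0$. Put $C_0=C_X(B)$ and $\Gamma=C_{\mathrm{Aut}(X)}(B)$. Say that $A$ has $n$ orbits on the factors, each of length $m$.

For each orbit $O$, choose $h_O\in H$ sending $0$ into $O$. For $i\in O$, choose $g_i\in Ah_O$ sending $0$ to $i$. Identify the $i$-th factor with $X$ by means of $g_i$.

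An element $h\in H$ maps factor $i$ to factor $hi$ by the automorphism induced by $g_{hi}^{-1}hg_i$. This automorphism normalizes $B$, so it lies in $\Gamma$ by (F). Its coset modulo $B$ depends only on $h$ and the $A$-orbit of $i$. The coset is trivial if $h\in A$.

Write $\Delta$ for diagonal embeddings. We have shown that $H$ acts through
$$W=W_0\wr S_n,\qquad\text{where }W_0=L\cdot\Delta\Gamma\le\mathrm{Aut}(X^m)\text{ and }L=B\wr S_m.$$
Here $L$ and $\Delta\Gamma$ commute and intersect in $\Delta B$.

On each block $X^m$, the group $A$ acts through $L$. It is transitive on the factors, and the stabilizer of a factor induces $B$. So the fixed subgroup of the block is $\Delta C_0$, and the invariant characters are the $\theta^{\otimes m}$ with $\theta\in\mathrm{IBr}_B(X)$.

*One block.* Send $\theta^{\otimes m}$ to $\psi=\Omega_X(f_m\theta)$. This is a $W_0$-equivariant bijection. The common stabilizer is $U=L\cdot\Delta\Gamma_\theta$.

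Consider the homomorphism $(\gamma,f)\mapsto(\Delta\gamma,f^{\otimes m})$ on $\widehat{\Gamma_\theta}(\theta)$. Like the homomorphism in (FR), it is $a\mapsto a^m$ on scalars and commutes with $\iota$. Both are surjective, and they have the same kernel. Together with Theorem 3.1, they give an isomorphism $j$ witnessing $\theta^{\otimes m}\sim_{\Delta\Gamma_\theta}\psi$.

Extend $\theta$ to $X\rtimes B$ and let $S_m$ permute the tensor factors. This gives a homomorphic lift $s:L\to\widehat U(\theta^{\otimes m})$. By Lemma 3.2, its image commutes with the preimage of $\Delta\Gamma_\theta$. The lift $s'(l)=(l,1)$ to $\widehat U(\psi)$ has the same property.

There is $\mu\in\mathrm{Hom}(B,k^\times)$ with $j(s(\Delta b))=\mu(b)s'(\Delta b)$ for all $b\in B$. By (F), $\mu$ extends to a homomorphism $\Gamma\to k^\times$ that is trivial on $\mathrm{inn}(C_0)$. Twisting $j$ by its inverse, we may assume $\mu=1$. Then $x\,s(l)\mapsto j(x)\,s'(l)$ is a well-defined isomorphism witnessing $\theta^{\otimes m}\sim_U\psi$.

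*Several blocks.* Take the product of these bijections. It is $W$-equivariant, so it suffices to check $\sim$ on one character from each orbit. Choose that character so that any two $W_0$-conjugate block components are equal.

Its stabilizer is the product of the block stabilizers, extended by the permutations of equal components. Take the tensor product of the block isomorphisms, using the same isomorphism for equal components. Let the permutations act on the tensor factors on both sides. This gives the required isomorphism. ∎

### 5.2 The induction

The Clifford-theoretic steps follow the pattern of [SV]. Put $Z=Z(T)\cap G$ and argue by induction on $|G:Z|$. By (GI), we may assume that $G$ has no normal Sylow $p$-subgroup. In particular, $G>Z$ and $p\nmid|A|$.

Let $K/Z$ be a chief factor of $T$ with $K\le G$. Call a bijection *good* if it is $H$-equivariant and preserves both obstruction classes and characters of $Z$.

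**Step 1. There is a good bijection $\mathrm{IBr}_A(G)\to\mathrm{IBr}_A(KC)$.** Here obstruction classes on the right are taken in $KH$.

Fix $\theta\in\mathrm{IBr}_A(K)$. Choose a central extension $T^*$ of $T_\theta/K$ by a cyclic group $Z^*$ whose order is that of $[\theta]$, together with $\nu\in\mathrm{IBr}(Z^*)$ such that $[\nu]=[\theta]$. By Lemma 2.1(c), $|Z^*|$ is prime to $|A|$.

The preimage of $AK/K$ is therefore $Z^*\times A^*$, with $A^*\cong A$. Let $G^*$ be the preimage of $G_\theta/K$. By coprime action, $N_{T^*}(A^*)$ and $C^*=C_{G^*}(A^*)$ are the preimages of $KH_\theta/K$ and $KC_\theta/K$.

Since $|G^*:Z^*|<|G:Z|$, induction applies to $(T^*,G^*,A^*)$. Restrict the resulting bijection to the characters over $\nu$ and apply (C2). We obtain an $H_\theta$-equivariant bijection
$$\mathrm{IBr}_A(G_\theta|\theta)\to\mathrm{IBr}(KC_\theta|\theta)$$
that preserves obstruction classes.

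Since $A^*$ centralizes $C^*$, (C1) and (C2) also show, without using induction:

$(**)$ Every member of $\mathrm{IBr}(KC|\theta)$ is $A$-invariant.

Choose such bijections for representatives $\theta$ of the $H$-orbits on $\mathrm{IBr}_A(K)$, and transport them by $H$. By (C1) and (C3), they assemble to a good bijection.

**Step 2. The case $K<G$.** By induction, the theorem holds for $(KH,K,A)$. Let $\theta\mapsto\theta'$ be the resulting bijection $\mathrm{IBr}_A(K)\to\mathrm{IBr}(K\cap C)$.

Since $[\theta]=[\theta']$, (C2) gives $H_\theta$-equivariant bijections
$$\mathrm{IBr}(KC_\theta|\theta)\to\mathrm{IBr}(C_\theta|\theta')$$
that preserve obstruction classes. By (C1), (C3) and $(**)$, they assemble to a good bijection $\mathrm{IBr}_A(KC)\to\mathrm{IBr}(C)$. Compose it with the bijection of Step 1.

**Step 3. The case $K=G$.** Since $G$ is not nilpotent, $G/Z$ is a direct power of a non-abelian simple group. Let $N$ be the universal covering group of $G/Z$. Then $H$ permutes the factors of $N$ transitively.

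There is an $H$-equivariant surjection $Z\times N\to G$ with central kernel $J$. It maps $Z\times C_N(A)$ onto $C$.

Take $\Omega_N$ from Proposition 5.1, and consider the map $\nu\times\theta\mapsto\nu\times\Omega_N(\theta)$, for $\nu\in\mathrm{IBr}(Z)$. We have $J=C_J(A)\times[J,A]$, and $A$-invariant characters are trivial on $[J,A]$. The relation $\sim$ preserves central characters. Hence $\nu\times\theta$ factors through $G$ exactly when its image factors through $C$. This gives an $H$-equivariant bijection $\Omega$ with property 1.

Let $\varphi=\nu\times\theta$, and let $\mathcal P$ be a projective representation of $T_\varphi$ associated to $\varphi$. Let $j$ witness $\theta\sim_{W_\theta}\Omega_N(\theta)$. For $h\in H_\varphi$ with image $\bar h\in W$, define $\mathcal P'(h)$ by
$$j(\bar h,\mathcal P(h))=(\bar h,\mathcal P'(h)).$$
Then $\mathcal P'$ has the same factor set as $\mathcal P$ on $H_\varphi$. It is associated to $\Omega(\varphi)$, because $j$ commutes with $\iota$. This gives property 2 and proves **Theorem A**. ∎

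## 6. A direct proof of Corollary B

The numerical statement has a proof that avoids Theorem C, [FR] and [FS]. The point is that, in a minimal case, $A$ can be replaced by a cyclic group.

We show by induction on $|G:Z|$ that
$$|\mathrm{IBr}_A(G|\nu)|=|\mathrm{IBr}(C|\nu)|\qquad\text{for }Z\le C\cap Z(G)\text{ and }\nu\in\mathrm{IBr}(Z).$$
By (GI), we may assume $p\nmid|A|$ and $G>Z$. Put $T=G\rtimes A$, so that $H=C\times A$. Let $K/Z$ be a chief factor of $T$ with $K\le G$.

Step 1, using only the numerical induction hypothesis, gives $|\mathrm{IBr}_A(G|\nu)|=|\mathrm{IBr}_A(KC|\nu)|$. So by induction we may assume $G=KC$. If $K/Z$ is abelian, then (GI) applies to $K$, and the argument of Step 2 finishes the proof.

Otherwise let $N$ be the universal covering group of $K/Z$, and use the coordinates of Proposition 5.1. Since $|A|$ and $|C|$ are coprime, the stabilizer of a factor in $H$ is the product of its stabilizers in $A$ and in $C$. So we may choose the $g_i$ to be the products $ac$, with $a$ and $c$ running over fixed transversals of these stabilizers. Then $C$ acts through $\Delta\Gamma\wr S_n$.

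Write $B=\langle b\rangle$, and let $\sigma\in\mathrm{Aut}(N)$ act on every block $X^m$ by
$$(x_1,\dots,x_m)\mapsto(b(x_m),x_1,\dots,x_{m-1}).$$
Then $\sigma$ commutes with the action of $C$, and its order $m|B|$ divides $|A|$. Moreover, $\sigma$ and $A$ have the same fixed points on $N$, on $\mathrm{IBr}(N)$ and on $\mathrm{Irr}(Z(N))$.

The last of these gives $[Z(N),\sigma]=[Z(N),A]$. This subgroup maps trivially to $G$, because $Z(N)$ maps into $Z$.

Extend $\sigma$ to $N\rtimes C$ by letting it fix $C$ pointwise. Suppose $(x,c)$ lies in the kernel of the surjection $N\rtimes C\to G$. Then $x$ is $A$-fixed modulo $Z(N)$, so $x\in C_N(A)Z(N)$. Hence $\sigma(x)x^{-1}\in[Z(N),\sigma]$. The kernel is therefore $\sigma$-stable, so $\sigma$ acts on $G$. By coprime action, $C_G(\sigma)=C$.

Statements (C3) and $(**)$ apply to both $A$ and $\langle\sigma\rangle$. For either group, they show that a character of $G=KC$ is invariant exactly when it lies over an invariant character of $K$. The two groups fix the same characters of $K$. So $\mathrm{IBr}_A(G)=\mathrm{IBr}_{\langle\sigma\rangle}(G)$, and Lemma 2.3 gives the result. ∎
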